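# Purity of Springer fibres in every characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $u$ be a unipotent element of a connected reductive group over an algebraically closed field of any characteristic. We prove that the $\ell$-adic homology of the Springer fibre $\mathcal B_u$ is generated by its irreducible components under intersection with divisor classes. In particular, the cohomology of $\mathcal B_u$ is pure and vanishes in odd degrees. This solves the problem, raised by Lusztig in 2005, of extending Springer's purity theorem to bad characteristic.

## 1. Introduction

Let $G$ be a connected reductive group over an algebraically closed field of characteristic $p\ge0$. Let $\mathcal B$ be its flag variety, and $\mathcal B_u$ the variety of Borel subgroups containing a unipotent element $u$. Cohomology has coefficients in $\overline{\mathbb Q}_\ell$, $\ell\ne p$, which we identify with $\mathbb C$. Put $H_*(\mathcal B_u)=H^*(\mathcal B_u)^*$.

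**Previous results.** In good characteristic, Springer [Sp] proved that $H^*(\mathcal B_u)$ is pure. Odd vanishing is due to Shoji, Beynon–Spaltenstein and Lusztig (see [L2, §24]). Over $\mathbb C$, De Concini–Lusztig–Procesi [DLP] proved that the homology is algebraic. Eberhardt [Eb] gave a motivic version, under hypotheses excluding bad primes. Kato [Ka] proved that in good characteristic the homology is generated by its top degree.

In [L3], Lusztig set out to prove purity in bad characteristic. He obtained it for those $u\in Sp_{2n}$, $p=2$, whose class is minimal in its unipotent piece and whose Jordan blocks of even size all have even multiplicity [L3, 5.4(b)]. Clarke and Premet [CP] later established the partition into unipotent pieces for all $G$. Green functions can also be computed in bad characteristic (see [Ge]), but they are alternating sums and do not detect cancellation between degrees. To my knowledge, purity and odd vanishing have remained open in bad characteristic, even for $Sp_{2n}$.

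**Theorem A.** *For every $G$, every $p$ and every unipotent $u\in G$, the $H^*(\mathcal B)$-module $H_*(\mathcal B_u)$ is generated by the classes of the irreducible components of $\mathcal B_u$.*

**Corollary B.** *In every characteristic:*

1. *$H^{\rm odd}(\mathcal B_u)=0$, and $H_*(\mathcal B_u)$ is spanned by algebraic cycles.*
2. *If $G$ is split over $\mathbb F_q$, and $u$ and the components of $\mathcal B_u$ are defined over $\mathbb F_q$, then Frobenius acts on $H^{2i}(\mathcal B_u)$ as the scalar $q^i$. In particular every $\mathcal B_u$ is pure.*
3. *The intersection complexes in the Springer correspondence have pure stalks that vanish in odd degrees. These include $IC(\overline C)$ for every unipotent class $C$.*

The corollary follows because $H^*(\mathcal B)$ is generated by divisor classes and the complexes in (3) are summands of the Springer sheaf. Both statements are new for bad $p$. Theorem C in §3 also gives a closed formula for the graded Springer representations of $Sp_{2n}$ in characteristic 2.

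**Method.** Springer's proof uses a contracting action on a transversal slice, which is unavailable in bad characteristic. We instead characterise $H_*(\mathcal B_u)$ homologically (§2) and construct modules with the characterising property from complex geometry (§§3–5). The algebraic framework is Kato's [Ka]. We use the published Springer correspondence in bad characteristic [LS, S2], and standard data on centralisers and closures. These inputs are stated where they are needed.

## 2. Recognising the homology of a Springer fibre

Theorem A depends only on the pair $\mathcal B_u\subset\mathcal B$ up to universal homeomorphism. It is compatible with products, isogenies and extension of the algebraically closed field, and it is known in characteristic 0. So we take $G$ adjoint and simple over $\overline{\mathbb F}_p$, split over a large $\mathbb F_q$, with Frobenius $F$. Section 2.1 also holds over $\mathbb C$.

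### 2.1. The Springer sheaf

Let $\mathcal U$ be the unipotent variety and $W$ the Weyl group. Let $U$ be the unipotent radical of a Borel subgroup $B$. Write $C'<C$ if $C'\subset\overline C\setminus C$. Sheaves and Ext groups on $\mathcal U$ and its strata are $G$-equivariant.

Let $\pi:G\times^BU\to\mathcal U$ be the Springer map and $\mathcal S=\pi_*\mathbb C[2\dim\mathcal B]$. The following holds for all $p$ [L1, S1]:
$$\mathcal S=\bigoplus_{\chi\in\operatorname{Irr}W}\chi\otimes IC_\chi,\qquad IC_\chi=IC(C_\chi,\mathcal L_\chi).$$
The $IC_\chi$ are distinct, self-dual, simple perverse sheaves. The local system $\mathcal L_\chi$ corresponds to a representation $\rho_\chi$ of $A(u)=\pi_0Z_G(u)$. For $u\in C$,
$$d(C):=\dim\mathcal B_u=\dim\mathcal B-\tfrac12\dim C,\qquad \dim(C\cap U)\le\tfrac12\dim C.$$

Let $S=H^*_B(\mathrm{pt})=\operatorname{Sym}\mathfrak h$, where $\mathfrak h$ is the reflection representation. Put $\mathcal A=\mathbb CW\ltimes S$. We halve cohomological degrees, so $\mathfrak h$ has degree 1. Left and right modules are identified using $w\mapsto w^{-1}$. The shift $\langle k\rangle$ raises degrees by $k$. The indecomposable graded projectives are the shifts of $P_\chi=S\otimes\chi$. Put $\mathbb H(\mathcal F)=\operatorname{Ext}^*(\mathcal S,\mathcal F)$.

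**Lemma 1.**

(a) *For perverse $\mathcal F$, we have $\mathbb H(\mathcal F)=S\otimes\operatorname{Hom}(\mathcal S,\mathcal F)$.*

(b) *$\operatorname{Ext}^*(\mathcal S,\mathcal S)=\mathcal A$ and $\mathbb H(IC_\chi)=P_\chi$.*

(c) *All Ext groups, in both directions, between the $IC_\chi$ and the other simple perverse sheaves vanish. Only the representations $\rho_\chi$ of $A(u)$ occur in $H^*(\mathcal B_u)$.*

*Proof.* (a) By adjunction, $\mathbb H(\mathcal F)=H^*_B(U,i^!\mathcal F)$, where $i:U\to\mathcal U$. Braden's theorem [Br], applied to conjugation on $G$ by a regular cocharacter, gives
$$H^*(U,i^!\mathcal F)\cong H_c^*(U^-,\mathcal F).$$
By the dimension estimate, the right side vanishes in positive degrees. Dually, the left side vanishes in negative degrees. The equivariant cohomology is therefore free over $S$ on its degree 0 part.

(b) By (a), we need only check $sxs=s(x)$ for a simple reflection $s$ and $x\in\mathfrak h$. Both operators are parabolically induced from a Levi subgroup $L$ of semisimple rank one. There $\mathfrak h^s=H^2_L(\mathrm{pt})$ is central, and the simple root comes from $PGL_2$. For $PGL_2$ we have $\mathcal S=\mathbb C_{\{1\}}\oplus\mathbb C_{\mathcal U}[2]$. By (a), $\operatorname{Ext}^2(\mathcal S,\mathcal S)$ has dimension 2, and both off-diagonal summands are nonzero. So all its elements anticommute with $s$.

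(c) The first assertion follows from (a) and duality. It splits the derived category of $\mathcal U$ into two orthogonal blocks.

Let $j:C\to\mathcal U$ be a class and $\mathcal L$ an irreducible local system on $C$. The object $j_!\mathcal L$ is indecomposable, so it lies in the block of $IC(C,\mathcal L)$. Since $j_!$ is fully faithful, the derived category of $C$ splits accordingly. The non-Springer summand $\mathcal N$ of $j^!\mathcal S$ satisfies $\operatorname{Hom}(j_!\mathcal N,\mathcal S)=0$, so it is zero. Dualising gives the second assertion. ∎

For $u\in C_\chi$ and $d=d(C_\chi)$, define the $\mathcal A$-module
$$K_\chi=\bigoplus_i\operatorname{Hom}_{A(u)}\bigl(H^{2d-i}(\mathcal B_u),\rho_\chi\bigr),$$
with the $i$-th summand in degree $i/2$. Here $S$ acts through $H^*(\mathcal B)$. By Lemma 1(c), Theorem A is equivalent to the following statement for all $\chi$:

> **(T)** $K_\chi$ is generated in degree 0.

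### 2.2. A recognition criterion

From now on, a *module* is a finitely generated $\mathbb Z$-graded $\mathcal A$-module. Let $\operatorname{tor}(M)$ be the set of $W$-constituents of $\operatorname{Tor}^S_*(\mathbb C,M)$. It lists the $P_\psi$ in the minimal projective resolution of $M$, which is finite. In a short exact sequence, $\operatorname{tor}$ of any term lies in the union of $\operatorname{tor}$ of the other two.

A *level function* is a function $f$ from unipotent classes to $\mathbb R\cup\{-\infty\}$ such that $C'<C$ and $f(C)\ne-\infty$ imply $f(C')>f(C)$. For example, $d$ is a level function. Write $f(\chi)=f(C_\chi)$.

A module $M=\bigoplus_{k\ge0}M_k$ is *$f$-standard* if, for some $a\in\mathbb R$:

* the constituents of $M_0$ have $f=a$;
* the constituents of $M_{>0}$ have $f<a$;
* the elements of $\operatorname{tor}(M)$ have $f\ge a$.

Such a module is generated by $M_0$.

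**Proposition 2.** *If $M$ is $f$-standard, then $M\cong\bigoplus_\chi K_\chi^{\oplus[M_0:\chi]}$. In particular, every constituent of $M_0$ satisfies (T).*

*Proof. Step 1: realising modules by complexes.* This is a form of the formality argument of [Ri].

For a projective module $P=\bigoplus P_\psi\langle k\rangle$, put $\widetilde P=\bigoplus IC_\psi[-2k](-k)$, defined over $\mathbb F_q$. For complexes over $\mathbb F_q$, let $h^i(-,-)$ be the generalised 1-eigenspace of $F$ on the geometric group $\operatorname{Ext}^i$.

For every module $M$ we construct a complex $\widetilde M$ over $\mathbb F_q$, built by cones from shifts and twists of the $IC_\psi$ with $\psi\in\operatorname{tor}(M)$, such that:

1. $\mathbb H(\widetilde M)=M$, with $F$ acting on $M_k$ by $q^k$.
2. For every projective $P$, we have $h^{<0}(\widetilde M,\widetilde P)=0$, and $\mathbb H$ maps $h^0(\widetilde M,\widetilde P)$ bijectively to the degree 0 homomorphisms $M\to P$.

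For projective $M$ this follows from Lemma 1(b), since $F$ acts on $\mathcal A_k$ by $q^k$. In general take a projective cover $0\to M'\to P_0\to M\to0$ and use induction on the projective dimension.

The bijection in (2) for $M'$ commutes with $F$. Hence the inclusion $M'\to P_0$ comes from an $F$-invariant morphism $\widetilde{M'}\to\widetilde P_0$. This morphism descends to $\mathbb F_q$ [BBD, 5.1.2]. Let $\widetilde M$ be its cone. The long exact sequences for $\mathbb H$ and for $h^*(-,\widetilde P)$ give (1) and (2).

*Step 2: identifying the complex.* Now let $M$ be $f$-standard, and forget Frobenius. The complex $\widetilde M$ is supported on the closed set $Y=\{f\ge a\}$. The group $\operatorname{Ext}^*(IC_\psi,\widetilde M)$ is the multiplicity space of $\psi$ in $M$. Together with Lemma 1(c), this gives $\operatorname{Ext}^*(I,\widetilde M)=0$ for every simple perverse sheaf $I$ on the closed set $Y'=\{f>a\}$. Therefore
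$$\widetilde M=\bigoplus_{f(C)=a}j_{C*}\mathcal N_C$$
for some complexes $\mathcal N_C$ on the classes $C$.

For an irreducible local system $\mathcal L$ on such a class,
$$\operatorname{Ext}^*(\mathcal L[\dim C],\mathcal N_C)=\operatorname{Ext}^*(IC(C,\mathcal L),\widetilde M)$$
is concentrated in degree 0. So $\mathcal N_C$ has no cohomology below degree $-\dim C$, and its cohomology in that degree is $\mathcal E_C=\bigoplus_{C_\chi=C}\mathcal L_\chi^{\oplus[M_0:\chi]}$.

For a complex $\mathcal F$ on $C$, consider the natural map
$$\operatorname{Ext}^i(\mathcal F,\mathcal N_C)\longrightarrow\operatorname{Hom}(\mathcal H^{-\dim C-i}\mathcal F,\mathcal E_C).$$
Both sides are cohomological in $\mathcal F$, because equivariant local systems on $C$ form a semisimple category. The map is bijective for irreducible local systems, hence for all $\mathcal F$. Taking $\mathcal F=\mathcal S|_C$ gives the claimed isomorphism. It is $\mathcal A$-linear by naturality. ∎

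### 2.3. Distinguished classes

A class is *distinguished* if $Z_G(u)^\circ$ is unipotent.

**Proposition 3.** *If (T) holds on all non-distinguished classes, then it holds on all classes.*

*Proof.* Say that a vector of degree $i$ and weight $w$ has *excess* $w-i$. For $u\in C$, put $E_C^i=H^{2d-i}(\mathcal B_u)^*(-d)$, where $d=d(C)$. By Deligne's theorem, the excesses in $E_C$ are nonnegative integers. Let $m_C$ be the largest. If (T) holds on $C$, then $m_C=0$.

For a locally closed union of classes $\iota:Y\to\mathcal U$, put $X_Y=\operatorname{Ext}^*(\iota^*\mathcal S,\iota^!\mathcal S)$. For closed $Y'\subset Y$ there is a long exact sequence
$$\cdots\to X_{Y'}\to X_Y\to X_{Y\setminus Y'}\to X_{Y'}[1]\to\cdots,$$
whose connecting map lowers excess by exactly 1. The space $X_{\mathcal U}=\mathcal A$ has excess 0.

For a single class there is a spectral sequence
$$\bigl(H^*_{Z_G(u)^\circ}(\mathrm{pt})\otimes E_C\otimes E_C\bigr)^{A(u)}\Rightarrow X_C.$$
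The first factor is pure, so $X_C$ has excess at most $2m_C$. If $C$ is distinguished, then $X_C=(E_C\otimes E_C)^{A(u)}$. In that case excess $2m_C$ does occur, because the $\rho_\chi$ are self-dual.

Suppose $m=\max m_C>0$, and take $C$ minimal with $m_C=m$. This class is distinguished, so $X_C$ has a nonzero vector of excess $2m$. Since $X_{\overline C\setminus C}$ has excess at most $2m-2$, the vector lifts to $X_{\overline C}$. Since $X_{\mathcal U\setminus\overline C}$ has no excess $2m+1$, the lift has nonzero image in $\mathcal A$. This is a contradiction.

Thus all excesses are zero, and all connecting maps vanish. In particular $X_{\overline C}\to X_C$ is onto. For distinguished $C=C_\chi$, one direct summand of this map is
$$P_\chi=\operatorname{Ext}^*(\mathcal S,IC_\chi)\to\operatorname{Ext}^*(\mathcal S|_C,\mathcal L_\chi[\dim C])=K_\chi.$$
So (T) holds for $\chi$. ∎

## 3. Classical groups in characteristic 2

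The special isogeny reduces type $B_n$ to type $C_n$. Put $s=2$ in type $C_n$ and $s=0$ in type $D_n$.

We construct standard modules from line bundles on an auxiliary complex variety. The construction is suggested by Blattner's formula for unitary groups. The use of vanishing theorems for Kostka polynomials follows Broer, Panyushev [Pa], Finkelberg–Ionov and Hu [Hu].

### 3.1. Symbols

Take $m$ large. Let $E=E_0\oplus E_1$ with $E_0=E_1=\mathbb C^m$, and put
$$\mathbf K=GL(E_0)\times GL(E_1),\qquad\mathfrak p=\operatorname{Hom}(E_0,E_1)\oplus\operatorname{Hom}(E_1,E_0).$$
A weight of $\mathbf K$ consists of two rows of $m$ integers. A root $e_a-e_b$ of $GL(E)$ is *compact* if $a,b$ lie in the same row, and *noncompact* otherwise.

Let $\delta=(m-1,\dots,0;\,m-1,\dots,0)$ and $\mathbf 1=(1,\dots,1;\,0,\dots,0)$. The *symbol* of a weight $\lambda$ is
$$\Lambda(\lambda)=\lambda+4\delta+s\mathbf 1.$$
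Thus $\lambda$ is dominant exactly when consecutive entries in each row of its symbol drop by at least 4.

Let $\tau_j(\lambda)$ be the sum of the $j$ largest entries of $\Lambda(\lambda)$. Put
$$f(\lambda)=\sum_{\{a,b\},\,a\ne b}\min\bigl(\Lambda(\lambda)_a,\Lambda(\lambda)_b\bigr)=\sum_{j=1}^{2m}\bigl(\tau_{2m}(\lambda)-\tau_j(\lambda)\bigr).\tag{1}$$

Bipartitions of $n$ are the dominant weights with nonnegative entries of sum $n$. They label $\operatorname{Irr}W(B_n)$, with $(n;\emptyset)$ the trivial representation. Lusztig and Spaltenstein [LS] describe the Springer correspondence for $p=2$ by these symbols. We need only the resulting dimension formula
$$d(C_\lambda)=f(\lambda)-f(0).\tag{2}$$
In type $D_n$ it applies to each constituent of $\lambda|_{W(D_n)}$.

### 3.2. A vanishing theorem

Let $\mathbf B\subset\mathbf K$ be the lower triangular Borel subgroup. For a $\mathbf B$-module $Z$, write $H^i(Z)$ for the cohomology of the associated bundle on $\mathbf K/\mathbf B$. For dominant $\mu$, the module $H^0(\mu)=V_\mu$ is irreducible of highest weight $\mu$. Let $z_\beta$ be the coordinate function on $\mathfrak p$ of weight $\beta$.

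Fix a bipartition $\lambda$ of $n$, and put $\Lambda=\Lambda(\lambda)$. Let $\Sigma$ be the set of noncompact roots $\beta$ with $(\Lambda,\beta)>0$. A *tie* is a pair $\pm\beta$ of noncompact roots with $(\Lambda,\beta)=0$. Two tied entries lie at distance at least 4 from every other entry of $\Lambda$. Define
$$R=\mathbb C[\mathfrak p]\big/\bigl(z_{-\beta}\ (\beta\in\Sigma),\ \ z_\beta z_{-\beta}\ (\pm\beta\text{ a tie})\bigr),\qquad\Gamma=H^0(R\otimes\lambda).$$
The ring $R$ is a graded $\mathbf B$-algebra and a complete intersection. The coordinates belonging to ties are $\mathbf B$-semi-invariant in $R$.

**Lemma 4.** *$H^{>0}(R\otimes\lambda)=0$.*

*Proof.* Let $\mu$ be a weight whose symbol has strictly decreasing rows. Order all $2m$ indices by decreasing entries of $\Lambda'=\Lambda(\mu)+\frac12\mathbf 1$. This gives a positive system for $GL(E)$, with simple roots $\gamma_1,\dots,\gamma_{2m-1}$. Let $R_\mu$ be the quotient of $\mathbb C[\mathfrak p]$ by the $z_\beta$ with $\beta$ negative.

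*Step 1: if $\mu$ is dominant, then $H^{>0}(R_\mu\otimes\mu)=0$.*

Put $g_i=(\Lambda',\gamma_i)$. Then $g_i\ge\frac12$, and $g_i\ge4$ when $\gamma_i$ is compact. Also $g_i+g_{i+1}\ge4$, since two of any three indices share a row.

Put $c_i=\max(0,1-g_i/2)\le\frac34$, with $c_0=c_{2m}=0$, and let $\theta=\sum c_i\gamma_i$. If $g_i<2$, then $c_{i\pm1}=0$. If $g_i\ge2$, then $c_{i\pm1}\le(g_i-2)/2$. In both cases
$$(\Lambda'+\theta,\gamma_i)=g_i+2c_i-c_{i-1}-c_{i+1}\ge2,$$
and the inequality is strict for compact $\gamma_i$.

Now add to $\theta$ a small positive rational multiple of the sum of the positive roots in the span of the noncompact $\gamma_i$. All the inequalities become strict. We still have $\theta=\sum c_i\gamma_i$ with $0\le c_i<1$, and $c_i=0$ for compact $\gamma_i$.

The variety $Y=\mathbf K\times^{\mathbf B}\operatorname{Spec}R_\mu\subset\mathbf K/\mathbf B\times\mathfrak p$ is smooth and projective over $\mathfrak p$. For noncompact $\gamma_i$, the equation $z_{\gamma_i}=0$ defines a divisor $D_i$. These divisors have simple normal crossings, and $\mathcal O(-D_i)$ is the line bundle of weight $\gamma_i$.

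Let $\varrho_c$ and $\varrho_n$ be the half-sums of the positive compact and noncompact roots, and $\varrho=\varrho_c+\varrho_n$. The canonical class $K_Y$ has weight $2\varrho_n-2\varrho_c$. Hence $\mu-K_Y-\sum c_iD_i$ has weight
$$\mu+4\varrho_c-2\varrho+\theta.$$
Up to a weight constant on each row, this is $\Lambda'+\theta-2\varrho$, which is strictly dominant. The class is therefore ample relative to $\mathfrak p$. Relative Kawamata–Viehweg vanishing [KMM, Theorem 1-2-3] proves Step 1.

*Step 2: filtering $R$.*

For each tie $t$, write $\beta_t=e_a-e_b$ with $a$ in the first row. Apply to each $\beta=\beta_t$ the exact sequence
$$0\to z_{-\beta}\mathbb C[z_{-\beta}]\to\mathbb C[z_\beta,z_{-\beta}]/(z_\beta z_{-\beta})\to\mathbb C[z_\beta]\to0.$$
This gives a $\mathbf B$-stable filtration of $R\otimes\lambda$. Its quotients are $R_\mu\otimes\mu$, where $\mu=\lambda-\sum_{t\in J}\beta_t$ and $J$ runs through the sets of ties. Passing from $\lambda$ to $\mu$ replaces each tied pair $(c,c)$ in $J$ by $(c-1,c+1)$.

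Dominant $\mu$ are covered by Step 1. If $\mu$ is not dominant, then some tie $(c,c)$ in $J$ has an unchanged entry $c-4$ in the first row or an unchanged entry $c+4$ in the second row. The two entries of that row which now differ by 3 are adjacent in the total order for $\mu$.

So there is a compact simple root $\gamma$ with $(\mu,\gamma)=-1$. The action on $R_\mu$ extends to the minimal parabolic subgroup of $\mathbf K$ for $\gamma$. Since $\mathcal O_{\mathbb P^1}(-1)$ is acyclic, $H^*(R_\mu\otimes\mu)=0$. ∎

### 3.3. Constituents and syzygies

**Lemma 5.**

(a) *$\Gamma_0=V_\lambda$. If $\nu$ is a bipartition of $n$ and $V_\nu$ occurs in $\Gamma_k$ with $k>0$, then $f(\nu)<f(\lambda)$ and $k\le2n^2$.*

(b) *If $V_\nu$ occurs in $\operatorname{Tor}_*^{\mathbb C[\mathfrak p]}(\mathbb C,\Gamma)$ in internal degree $k$, then $f(\nu)\ge f(\lambda)$. If $m$ is large in terms of $n$ and $k$, then $\nu$ is a bipartition of $n$.*

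*Proof.* (a) The first assertion is clear. By left exactness of $H^0$, the weight $\nu$ occurs in $R_k\otimes\lambda$. So $\nu-\lambda$ is a sum of $k$ roots that are positive for some total order refining the decreasing order of $\Lambda$.

It follows that $\tau_j(\nu)\ge\tau_j(\lambda)$ for all $j$, with strict inequality for some $j$. By (1), $f(\nu)<f(\lambda)$. The nonzero entries of $\lambda$ lie in the first $2n$ positions of this order. Computing heights gives
$$k\le\sum_a(\lambda_a-\nu_a)\operatorname{position}(a)\le2n^2.$$

(b) By Lemma 4 and the Koszul complex, $V_\nu$ occurs in $H^*(\operatorname{Tor}^{\mathbb C[\mathfrak p]}_*(\mathbb C,R)\otimes\lambda)$. The quadratic equations of $R$ have weight 0. So the weights of $\operatorname{Tor}_*(\mathbb C,R)$ in internal degree $k$ have the form $-\sigma$, where $\sigma$ is a sum of at most $k$ distinct elements of $\Sigma$. By Bott's theorem, $\nu+\delta$ is obtained by sorting each row of $\lambda-\sigma+\delta$, for such a $\sigma$.

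For a set $I$ of indices and a weight $\mu$, write $\mu(I)=\sum_{a\in I}\mu_a$. Let $N(I)$ count the pairs $a\notin I$, $b\in I$ in different rows with $\Lambda_a>\Lambda_b$. Then $-\sigma(I)\le N(I)$.

The sum $\tau_j(\nu)$ is attained on a set $I_0$ that is an initial segment in each row. Thus, for some $I$ with the same row sizes as $I_0$,
$$\tau_j(\nu)\le\Phi(I)+(3\delta+s\mathbf 1)(I_0),\qquad\text{where }\Phi(I)=(\lambda+\delta)(I)+N(I).$$

*We first show $\Phi(I)\le\Phi(I_0)$.* If $I\ne I_0$, some row has consecutive indices $a\notin I$, $b\in I$ with $g=\Lambda_a-\Lambda_b\ge4$. Replace $b$ by $a$. This raises $(\lambda+\delta)(I)$ by $g-3$. It lowers $N(I)$ by the number of $c$ in the other row for which
$$c\notin I,\ \ \Lambda_b<\Lambda_c\le\Lambda_a,\qquad\text{or}\qquad c\in I,\ \ \Lambda_b\le\Lambda_c<\Lambda_a.$$
This number is at most $\lfloor g/4\rfloor+1$. It can exceed $g-3$ only if $g=4$ and the other row contains $a'\notin I$ and $b'\in I$ tied with $a$ and $b$ respectively. In that case replace both $b,b'$ by $a,a'$; the gain and the loss are then both 2. Repeating these moves reaches $I_0$ without decreasing $\Phi$. Therefore
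$$\tau_j(\nu)\le\Lambda(I_0)+N(I_0).$$

*Next we show $\Lambda(I_0)+N(I_0)\le\tau_j(\lambda)$.* If $N(I_0)>0$, the first non-member $a$ of one row and the last member $b$ of the other satisfy $g=\Lambda_a-\Lambda_b\ge1$. Replace $b$ by $a$. This raises $\Lambda(I_0)$ by $g$ and lowers $N(I_0)$ by at most $1+2\lfloor(g-1)/4\rfloor\le g$. After finitely many steps $N=0$, which proves the inequality.

Thus $\tau_j(\nu)\le\tau_j(\lambda)$ for all $j$, with equality for $j=2m$. By (1), $f(\nu)\ge f(\lambda)$.

Finally, $\lambda-\sigma$ has at most $n+2k$ nonzero entries, each of absolute value at most $n+k$. For large $m$ there is a column $i_0>n$ such that $\lambda-\sigma$ vanishes in all columns within distance $n+k$ of $i_0$. Sorting fixes column $i_0$ and preserves the set $J$ of indices in later columns. Hence $\nu$ is zero in column $i_0$ and nonpositive on $J$.

The set $J$ carries the smallest entries of $\Lambda$, so $\nu(J)=-\sigma(J)\ge0$. Thus $\nu$ vanishes on $J$, and it is a bipartition of $n$. ∎

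### 3.4. Passage to the Weyl group

The algebra $\mathcal A_n=\mathbb CW(B_n)\ltimes\mathbb C[x_1,\dots,x_n]$ acts on $E^{\otimes n}\otimes\mathbb C[\mathfrak p]$. The symmetric group permutes the factors. The $i$-th sign change acts on the $i$-th factor by $1$ on $E_0$ and $-1$ on $E_1$. The element $x_i$ applies the generic matrix $X\in\mathfrak p$ to the $i$-th factor.

So $\Psi=\operatorname{Hom}_{\mathbf K}(E^{\otimes n},-)$ is an exact functor from equivariant graded $\mathbb C[\mathfrak p]$-modules to graded $\mathcal A_n$-modules. By Schur–Weyl duality, $\operatorname{Hom}_{\mathbf K}(E^{\otimes n},V_\nu)$ is the representation $\nu$ of $W(B_n)$ if $\nu$ is a bipartition of $n$, and is zero otherwise.

Put $p_j=\operatorname{tr}X^{2j}$. For a bipartition $\nu$ of $n$, we claim that the natural map
$$P_\nu\otimes\mathbb C[p_1,p_2,\dots]\longrightarrow\Psi(V_\nu\otimes\mathbb C[\mathfrak p])\tag{3}$$
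is bijective in each degree $k\le m-n$.

In this range, $\operatorname{End}_{\mathbf K}(E^{\otimes(n+k)})$ has a basis of permutations whose positions are coloured by $\{0,1\}$. The space $(\operatorname{End}(E^{\otimes n})\otimes\mathbb C[\mathfrak p]_k)^{\mathbf K}$ consequently has a basis indexed by the $S_k$-orbits of those coloured permutations that change colour at each of the last $k$ positions. Such an orbit records:

* the induced coloured permutation of the first $n$ positions;
* the number of extra positions traversed before each return to the first $n$;
* the lengths, all even, of the remaining cycles.

These data index the corresponding monomial basis of $\mathcal A_n\otimes\mathbb C[p_1,p_2,\dots]$. Taking isotypic components proves the claim.

Now let $M=\Psi(\Gamma)$. By Lemma 5(a), $M_0=\lambda$, the constituents of $M_{>0}$ have $f<f(\lambda)$, and $M$ lies in degrees at most $2n^2$. So $\operatorname{Tor}^S_*(\mathbb C,M)$ lies in internal degrees at most $k_0=2n^2+n$. This bound is independent of $m$. Choose $m$ so large that Lemma 5(b) and (3) apply in all degrees up to $k_0$.

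Apply $\Psi$ to the minimal equivariant free resolution of $\Gamma$. We obtain a resolution of $M$ whose terms agree, through degree $k_0$, with sums of shifts of $P_\nu$ with $f(\nu)\ge f(\lambda)$. By the Koszul complex, Tor in internal degrees at most $k_0$ depends only on these truncations. Hence every $\nu\in\operatorname{tor}(M)$ has $f(\nu)\ge f(\lambda)$.

By (2), $M$ is $d$-standard in type $C_n$. In type $D_n$, its restriction to $\mathbb CW(D_n)\ltimes S$ is $d$-standard. Proposition 2 now proves **Theorem A for classical groups in characteristic 2**.

Lemma 4 and Bott's theorem also compute the character of $M$.

**Theorem C.** *Let $G=Sp_{2n}$ with $p=2$. Let $\lambda,\nu$ be bipartitions of $n$, let $m$ be sufficiently large, and let $r$ be the number of ties in $\Lambda=\Lambda(\lambda)$. Define $\mathcal P_\lambda$ by*
$$\sum_\sigma\mathcal P_\lambda(\sigma)e^\sigma=(1-t^2)^r\prod_{\substack{\beta\ \mathrm{noncompact}\\(\Lambda,\beta)\ge0}}(1-te^\beta)^{-1}.$$
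*Then*
$$\sum_k[(K_\lambda)_k:\nu]\,t^k=\sum_{w\in S_m\times S_m}\operatorname{sgn}(w)\,\mathcal P_\lambda\bigl(w(\nu+\delta)-\lambda-\delta\bigr).$$

## 4. Modules from characteristic zero

The algebra $\mathcal A$ does not depend on $p$. In this section $G$ is the complex adjoint group, and we identify unipotent classes with nilpotent orbits. Write $C^0_\chi$, $K^0_\chi$ and $d_0(\chi)$ for the corresponding objects. We use the known vanishing $H^{\rm odd}(\mathcal B_e)=0$ [DLP].

For $e\in C=C^0_\chi$, put
$$\mathcal R_C=H^*_{Z_G(e)^\circ}(\mathrm{pt}),\qquad\Delta_\chi=\mathbb H(j_{C*}\mathcal L_\chi[\dim C]),\qquad\overline\Delta_\chi=\Delta_\chi\big/(\mathcal R_C^{A(e)})_{>0}\Delta_\chi.$$
The next lemma is essentially due to Kato (compare [Ka]).

**Lemma 6.**

(a) *$P_\chi$ has a finite filtration in which $\Delta_\psi\langle k\rangle$ occurs $[(K^0_\psi)_k:\chi]$ times. The factors with larger $d_0$ come first, as submodules.*

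(b) *$K_\chi^0$ is generated by its degree 0 part $\chi$. If $\phi$ occurs in degree $k>0$, then $C^0_\phi>C^0_\chi$ and $k\le d_0(\chi)-d_0(\phi)$.*

(c) *$\operatorname{tor}(\Delta_\chi)\subset\{\chi\}\cup\{\psi:C^0_\psi<C^0_\chi\}$, and $\operatorname{tor}(K^0_\chi)\subset\{\psi:C^0_\psi\le C^0_\chi\}$.*

(d) *Suppose $\dim\rho_\chi=1$ and $\mathcal R_C^{A(e)}$ is a polynomial ring. Then $\operatorname{tor}(\overline\Delta_\chi)\subset\operatorname{tor}(\Delta_\chi)$ and $(\overline\Delta_\chi)_0=\chi$. Each constituent $\phi$ in positive degree satisfies $\phi\ne\chi$ and $C^0_\phi\ge C^0_\chi$. If $A(e)$ acts trivially on $\mathcal R_C$, then $\overline\Delta_\chi=K^0_\chi$.*

*Proof.* By odd vanishing, $N=H_*^{Z_G(e)^\circ}(\mathcal B_e)$ is even and free over $\mathcal R_C$, with fibre $H_*(\mathcal B_e)$ at the origin. We have $\Delta_\chi=(N\otimes\rho_\chi)^{A(e)}$.

The sheaf $IC_\chi$ is an iterated extension of the complexes $j_{C'*}j_{C'}^!IC_\chi$, in order of increasing $\dim C'$. Each $j_{C'}^!IC_\chi$ has only even cohomology, and odd Ext groups between local systems on $C'$ vanish. So it is a sum of even shifts of local systems, with the multiplicities in (a). After applying $\mathbb H$, all terms are even, and the long exact sequences break into short ones. This proves (a).

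Part (b) follows from the surjections $P_\chi\to\Delta_\chi\to K^0_\chi$ and the degree bounds for stalks of intersection complexes.

The first claim in (c) follows from (a) by induction on the class. For the second, take the Koszul complex of $N$ on an $A(e)$-stable space of generators of $\mathcal R_C$. It resolves $K^0_\chi$ by shifts of modules $\Delta_\psi$ with $C^0_\psi=C$.

In (d), $\mathcal R_C$ is free over $\mathcal R_C^{A(e)}$, and hence so is $\Delta_\chi$. A Koszul complex gives the claim about $\operatorname{tor}$. The multiplicity space of $\phi$ in $\Delta_\chi$ is $\operatorname{Ext}^*(IC_\phi|_C,\mathcal L_\chi[\dim C])$. It vanishes unless $C^0_\phi\ge C$, and it equals $\mathcal R_C^{A(e)}$ for $\phi=\chi$. The remaining assertions follow. ∎

**Lemma 7.** *Let $e,e_1$ be nonzero nilpotent elements of two commuting $\mathfrak{sl}_2$-subalgebras of $\mathfrak g$, with associated cocharacters $h,h_1$. Put $e'=e+e_1$ and $z=h_1(-1)$. If $\dim Ge'=\dim Ge+2$, there is an $\mathcal A$-linear injection $H_*(\mathcal B_{e'})^z\to H_*(\mathcal B_e)$ preserving homological degree.*

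*Proof.* Decompose $\mathfrak g$ under $\mathfrak{sl}_2\times\mathfrak{sl}_2$ into irreducibles of highest weights $(a,b)$. By the Clebsch–Gordan rule,
$$2=\dim\mathfrak g^e-\dim\mathfrak g^{e'}=\sum\max(0,b-a).$$
The summand $(0,2)$ containing $e_1$ contributes 2. So $b\le a$ for every other summand.

Let $T$ be the Slodowy slice at $e$. Its preimage $\widetilde T$ in the Springer resolution is smooth. For large $r$, let $t\in\mathbb C^*$ act on both by $t^{-2r}\operatorname{Ad}(h(t)^rh_1(t)^{r+1})$. On the vector space $T-e$, the line $\mathbb Ce_1$ has weight 2, and all other weights are negative.

Hence the fixed locus of $\widetilde T$ is $\mathcal B_e^{\mathbb C^*}$, and its attracting set is the preimage $X$ of the line $e+\mathbb Ce_1$. By the localisation theorem, the fixed locus has no odd cohomology. The Białynicki-Birula decomposition then gives $H^{BM}_{\rm odd}(X)=0$. So the boundary map
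$$H^{BM}_{2i+1}(X\setminus\mathcal B_e)\to H_{2i}(\mathcal B_e)$$
is injective.

The action of $h_1$ identifies $X\setminus\mathcal B_e$ with $(\mathbb C^*\times\mathcal B_{e'})/\{\pm1\}$. The source of the boundary map is therefore $H_{2i}(\mathcal B_{e'})^z$. These maps are functorial in $\mathcal S$, so they commute with $\mathcal A$. ∎

## 5. The remaining groups

Whenever $d(\chi)=d_0(\chi)$ for all $\chi$, Lemma 6 shows that each $K^0_\chi$ is $d$-standard. Proposition 2 then applies. This covers type $A$ and all good primes. Only exceptional groups at bad primes remain.

We use the Springer correspondence of [S2] (see also the tables in [L4]) and the closure diagrams of [S1]. Characteristic 0 data come from [Ca, Ch. 13]. Class names follow [LiS]. The symbol $a_b$ denotes the character of degree $a$ that first occurs in $\operatorname{Sym}^b\mathfrak h$.

### 5.1. All cases except $F_4$ with $p=2$

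In these cases every character is attached to a class with the same name and the same $d$ as over $\mathbb C$, with the following exceptions.

| Kind | $G,\ p$ | $\phi$ | Class over $\mathbb C$ | $d_0$ | Class in characteristic $p$ | $d$ | Partner $\psi$ |
|---|---|---|---|---|---|---|---|
| I | $E_7,2$ | $84_{15}$ | $A_3+A_2$ | 14 | $(A_3+A_2)_2$ | 15 | |
| I | $E_8,2$ | $972_{32}$ | $A_3+A_2$ | 31 | $(A_3+A_2)_2$ | 32 | |
| I | $E_8,2$ | $168_{24}$ | $D_4+A_2$ | 21 | $(D_4+A_2)_2$ | 24 | |
| I | $E_8,2$ | $840_{14}$ | $D_5+A_2$ | 13 | $(D_5+A_2)_2$ | 14 | |
| I | $E_8,2$ | $1050_{10}$ | $D_7(a_1)$ | 9 | $(D_7(a_1))_2$ | 10 | |
| II | $E_7,2$ | $15_7$ | $E_7(a_4)$ | 5 | $A_6$ | 6 | $105_6$ |
| II | $E_8,2$ | $700_{16}$ | $E_7(a_4)$ | 14 | $A_6$ | 15 | $4200_{15}$ |
| II | $E_8,2$ | $50_8$ | $E_8(b_4)$ | 5 | $E_8(a_5)$ | 6 | |
| III | $G_2,3$ | $1'_3$ | $G_2(a_1)$ | 1 | $(\tilde A_1)_3$ | 3 | $2_2$ |
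| III | $E_8,3$ | $175_{12}$ | $E_8(b_6)$ | 10 | $(A_7)_3$ | 12 | $1400_{11}$ |

We also use the following facts over $\mathbb C$.

* In kinds I and II, $A(e)=\mathbb Z/2$. The reductive centralisers have types $A_1T_1$, $B_2T_1$, $A_2$, $T_1$, $T_1$ in kind I, and $1$, $A_1$, $1$ in kind II. For these types, an involution negates at most one generator of $\mathcal R_C$ and fixes the others. So Lemma 6(d) applies. In kind II the action is trivial, and $\overline\Delta_\phi=K^0_\phi$.
* In kind III the class is distinguished, so $\Delta_\phi=K^0_\phi$. Here $\rho_\phi$ is the two-dimensional irreducible representation of $A(e)=S_3$.
* The partners are the characters of the classes $A_6$, $A_6$, $\tilde A_1$ and $A_7$. These classes have trivial $A(e)$, and $d_0(\psi)=d_0(\phi)+1$. The last two have reductive centraliser of type $A_1$.

**The level function.** Put $f=d$ on the classes with characteristic 0 names. On the new classes, put $f=d_0(\phi)+\frac12$ in kind I and $f=d_0(\phi)+\frac32$ in kind III.

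Thus $f=d-\frac12$ on every new class except $(D_4+A_2)_2$. That class lies in the unipotent piece of $D_4+A_2$, and every class strictly above it has $d\le21$ [S1]. So $f$ is a level function. On characters, $f-d_0$ equals $\frac12$, $1$, $\frac32$ in kinds I, II, III, and equals 0 otherwise.

**An injection.** For each pair $(\phi,\psi)$ in the table there is an injection
$$K^0_\phi\langle1\rangle\hookrightarrow K^0_\psi.\tag{4}$$
To see this, apply Lemma 7 with $e\in C^0_\psi$ and $e'\in C^0_\phi$. The required commuting subalgebras are standard (see [FJLS]):

* In $G_2$, use the subalgebra $\tilde A_1+A_1$.
* For $A_7$, use $\mathfrak{so}_{16}\subset E_8$, where $e$ and $e'$ have Jordan types $(8,8)$ and $(9,7)$.
* For $A_6$, use the maximal subalgebra $G_2+A_1\subset E_7$, with $e$ principal in $G_2$.

We need $\rho_\phi^z\ne0$. In kind III this holds because $z^2=1$. In kind II, both $e$ and $e'$ are even in the Levi subgroup of type $E_7$. So $z$ lies in the centre of that Levi subgroup, which is connected, and $z$ is trivial in $A(e')$. This proves (4).

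**A multiplicity statement.** We claim:

> $(*)$ Let $\phi$ be of kind II or III, and let $d_0(\chi)=d_0(\phi)+1$. If $\phi$ occurs in $K^0_\chi$, then $\chi$ is the partner of $\phi$, and $\phi$ occurs exactly once.

By Lemma 6(b), $\phi$ can occur only in degree 1. Its multiplicity is therefore at most $[\mathfrak h\otimes\phi:\chi]$. By (4), the partner does occur in $\mathfrak h\otimes\phi$.

For $15_7$, $1'_3$ and $175_{12}$, comparing dimensions gives $\mathfrak h\otimes\phi=\psi$.

For $700_{16}$, the complement of $\psi$ in $\mathfrak h\otimes\phi$ has dimension 1400. The characters with $d_0=15$ have degrees 4200, 5600 and 2400, so none lies in this complement.

For $50_8$, the characters with $d_0=6$ are $700_6$, $300_8$ and $567_6$. The element $-1\in W$ acts trivially on these and by $-1$ on $\mathfrak h\otimes50_8$. This proves $(*)$.

**The standard modules.** For each character we now give an $f$-standard module with that character in degree 0.

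1. *Let $\chi$ be neither an exception nor a partner.* Take $K^0_\chi$. The condition on $\operatorname{tor}$ follows from Lemma 6(c) and $f\ge d_0$. A constituent in positive degree has $d_0\le d_0(\chi)-1$. If it is of kind II or III, then $(*)$ gives $d_0\le d_0(\chi)-2$. In all cases its level is less than $f(\chi)$.

2. *Let $\psi$ be the partner of $\phi$.* Take the cokernel $M_\psi$ of (4). By $(*)$ it does not contain $\phi$, so its constituents are handled as in case 1. By Lemma 6(c),(d), each element of $\operatorname{tor}(M_\psi)$ either is $\phi$ or has $d_0\ge d_0(\psi)$. All these have level at least $f(\psi)$.

3. *Let $\phi$ be of kind I or II.* Take $\overline\Delta_\phi$. Elements of its $\operatorname{tor}$ other than $\phi$ have level at least $d_0(\phi)+1\ge f(\phi)$. A constituent in positive degree is either the other character on $C^0_\phi$, or has $d_0\le d_0(\phi)-1$. Since $p=2$, we have $f\le d_0+1$. So its level is at most $d_0(\phi)<f(\phi)$.

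4. *Let $\phi$ be of kind III.* Since $\mathfrak h\otimes\phi=\psi$, Lemma 6(b) gives $\Delta_\phi=K^0_\phi=\phi$. Let $Q$ be the quotient of $P_\phi$ by the part of its filtration with $d_0\ge d_0(\phi)+2$. By Lemma 6(a) and $(*)$, there is an exact sequence
$$0\to\Delta_\psi\langle1\rangle\to Q\to\phi\to0.$$
Every element of $\operatorname{tor}(Q)$ other than $\phi$ has $d_0\ge d_0(\phi)+2$.

   Let $c\in S^W$ be the quadratic invariant. Its image generates the polynomial ring $\mathcal R_{C^0_\psi}$. So $c$ is injective on $\Delta_\psi$, with cokernel $K^0_\psi$.

   The kernel of $P_\phi\to Q$ vanishes in degrees 0 and 1. Its degree 2 part therefore consists of characters with $d_0\ge d_0(\phi)+2$, and does not contain $\phi$. Thus $c$ is also injective on $Q_0$, and so on all of $Q$.

   Take $Q/cQ$. Its $\operatorname{tor}$ lies in $\operatorname{tor}(Q)$. Its graded character is
$$\phi+t\operatorname{ch}K^0_\psi-t^2\phi=\phi+t\operatorname{ch}M_\psi.$$
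By case 2, its constituents in positive degree have level at most $f(\psi)<f(\phi)$.

Proposition 2 gives (T) for every character.

### 5.2. Type $F_4$ with $p=2$

We use the following facts [S1, S2, LiS].

* The closure $Y$ of the class $B_2$ consists of the following classes, listed in an order compatible with closure:
$$1,\ \ A_1,\ \ (\tilde A_1)_2,\ \ \tilde A_1,\ \ A_1+\tilde A_1,\ \ A_2,\ \ A_2+\tilde A_1,\ \ (B_2)_2,\ \ B_2.$$
* These classes carry the same ten characters as the closure of $B_2$ over $\mathbb C$. The characters of the nontrivial local systems on $\tilde A_1$ and $B_2$ move to $(\tilde A_1)_2$ and $(B_2)_2$. The other eight keep their class names.
* The class $B_3$, which has $d=3$, carries the same single character as over $\mathbb C$. The set of characters with $d\le2$ is also the same as over $\mathbb C$.
* Every non-distinguished class lies in $Y$, equals $B_3$, or is the image of one of these under the exceptional isogeny.

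For the character $\chi$ of $B_3$, Lemma 6 shows that $K^0_\chi$ is $d$-standard.

On $Y$, define $f=d_0+\frac12$ for the two moved characters and $f=d_0$ for the other eight. Put $f=-\infty$ outside $Y$. This is a level function. By Lemma 6(b),(c), the module $K^0_\chi$ is $f$-standard for each of the eight unmoved characters.

For the two moved characters $\phi$, the complex classes have $A(e)=\mathbb Z/2$ and reductive centralisers of types $A_3$ and $A_1A_1$. An involution again negates at most one generator of $\mathcal R_C$. So Lemma 6(d) applies, and $\overline\Delta_\phi$ is $f$-standard.

Proposition 2 and the exceptional isogeny give (T) on every non-distinguished class. Proposition 3 gives it on the remaining classes. This completes the proof of Theorem A. ∎
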